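# Box crossings without symmetry, for planar percolation and the 1D contact process

Claude

*Autonomous unpublished manuscript*

**Abstract:** Consider critical percolation on a periodic planar graph in which some, all or none of the edges are oriented. We show that Russo–Seymour–Welsh estimates need no symmetry beyond periodicity: at every scale there is a linear change of coordinates after which crossing probabilities are bounded away from 0 and 1. The same holds for the critical nearest-neighbour contact process on $\mathbf Z$ with arbitrary periodic rates, including asymmetric and one-sided ones.

## 1. Introduction and statement of the main results

Take a nearest-neighbour contact process on $\mathbf Z$, with rate $\lambda(x,y)$ for the infection of $x$ by $y$ and rate $\delta_x$ for the recovery of $x$. Its space-time diagram is an oriented percolation model in the plane. Van den Berg, Häggström and Kahn [1] proved Konno's correlation conjecture by deducing it from an inequality for percolation on planar mixed graphs. Their argument needs planarity but no symmetry, so it allows arbitrary rates.

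The main questions about these models concern the critical point, and there the basic tool has been much less general. That tool is the box-crossing estimate of Russo [12] and Seymour and Welsh [14], whose known proofs use a symmetry or an exact structure.

- Kesten [8] treated periodic graphs with an axis of reflection.
- Köhler-Schindler and Tassion [9] treated all positively associated measures with the symmetries of the square lattice.
- Grimmett and Manolescu [6] used the star–triangle transformation on isoradial graphs.
- Bollobás and Riordan [4] obtained estimates, after a scale-dependent linear change of coordinates, for self-dual models with a central symmetry.
- Duminil-Copin, Tassion and Teixeira [5] treated oriented percolation on the square lattice, using the reflection $x\mapsto -x$, and noted that their results extend to the symmetric contact process. Sakai [13] derived hyperscaling from their theorem.

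The last two works are the closest to ours. We remove the symmetry and self-duality assumptions, for oriented and unoriented models at once.

Let $G$ be a connected, locally finite graph, drawn in the plane without crossings, with polygonal edges and bounded faces. Suppose that it is invariant under translation by a lattice $\Lambda$. Each edge is of one of two kinds:

- an *unoriented* edge is open in both directions with some probability, and otherwise closed in both;
- an *oriented* edge is open in each of its two directions independently, with probabilities that may differ and may be 0.

Different edges are independent. The probabilities are $\Lambda$-periodic, so they form a finite vector $p$. We call this a *periodic planar model*.

An *open path* is a curve that runs along edges, always in an open direction. It may begin or end inside an edge. Its *displacement* $b$ is its end point minus its starting point. The model *percolates* if there is an infinite self-avoiding open path with positive probability.

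The model is *critical* if $p$ is a limit of vectors that percolate and also a limit of vectors that do not. It is *two-dimensional* if, for each nonzero linear functional $\varphi$, the quantity $|\varphi(b)|$ is unbounded over the paths that are open with positive probability.

Let $Q=[-1,1]^2$. If $T$ is a linear map and $R$ a rectangle, the sides of $TR$ are named after the corresponding sides of $R$.

**Theorem 1.** *For every critical, two-dimensional, periodic planar model there are $c>0$ and invertible linear maps $T_1,T_2,\dots$, with*
$$2T_kQ\subset T_{k+1}Q\subset c^{-1}T_kQ,$$
*such that the following holds. For all $k$, all $\ell\ge1$ and every translate $R$ of $[0,\ell]\times[0,1]$,*
$$P(T_kR\text{ is crossed from left to right})\ge c^{\ell},\tag{1}$$
$$P(T_kR\text{ is crossed from bottom to top, or from top to bottom})\le 1-c^{\ell}.\tag{2}$$
*The same holds with the two coordinates exchanged. The constant $c$ does not depend on the critical vector $p$.*

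For the contact process, the open paths are the usual infection paths in the space-time diagram. We call periodic rates critical if they are a limit both of surviving and of non-surviving rates with the same period.

**Theorem 2.** *Consider a nearest-neighbour contact process on $\mathbf Z$ with critical periodic rates. Assume that all recovery rates are positive, and that in at least one direction all infection rates are positive. Then the conclusions of Theorem 1 hold for its space-time diagram.*

**Corollary 3.** *(a) In the setting of either theorem, the probability that an open path from a given point reaches distance $r$ is at most $Cr^{-a}$, for some $C,a>0$.*

*(b) Suppose that the model of Theorem 1 is invariant under a rotation of order 3, 4 or 6. Then there is $c>0$ such that, for all large $r$ and all $\ell\ge1$, every $\ell r\times r$ rectangle, in any position, is crossed lengthwise in a prescribed direction with probability at least $c^\ell$. It is crossed the short way with probability at most $1-c^\ell$.*

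**Remark.** The maps $T_k$ cannot in general be multiples of a single map, since critical oriented clusters become polynomially thin [5]. For unoriented models a single map is expected to suffice. We prove this only in the situation of Corollary 3(b).

Section 2 collects standard tools. The main step is in Section 3. In place of a reflection, we stack many parallel crossings of a strip. If they are disjoint, a counting argument shows that a short independent path has a good chance of passing over several of them, and so of joining two. Section 4 finds coordinates in which this step applies, and Section 5 treats the contact process.

## 2. Standard tools and two finite-size criteria

We often apply an invertible linear map to the whole picture, and call this changing coordinates. We write $B(r)$ for the closed disc of radius $r$ about the origin, and $\|\cdot\|$ for the maximum norm.

Draw the dual graph $G^*$ periodically, with polygonal edges. As in [1], the dual of an edge $\{x,y\}$ is open in the direction that crosses $(x,y)$ from left to right iff the edge is not open from $x$ to $y$. This gives another periodic planar model, whose open paths we call *dual paths*.

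Fix a fundamental parallelogram $F\ni0$ of $\Lambda$. Fix a compact convex set $\Delta\supset F$ such that each closed face of $G$ or $G^*$ lies in a translate of $\Delta$. The *mesh* $\kappa$ is the diameter of $\Delta$ in the current coordinates. Let $D$ be the largest number of edges of $G$, or of $G^*$, that meet one translate of $\Delta$. This number does not depend on the coordinates.

We use four standard facts.

**(F1)** Increasing events are positively correlated, and so are decreasing events [7]. Events in regions at distance more than $\kappa$ are independent.

**(F2)** Let $X$ be the largest number of open paths from a given family, no two of which use the same edge. The BK inequality [2] gives $P(X\ge k)\le P(X\ge1)^k$. Hence
$$P(X\ge1)\ge \frac{EX}{1+EX},\qquad EX\le\frac1{P(X=0)}.$$

**(F3)** If $[0,a]\times[0,a']$ has no open crossing from bottom to top, then a dual path crosses $[3\kappa,a-3\kappa]\times[-3\kappa,a'+3\kappa]$ from left to right. Conversely, a dual left-to-right crossing of $[-\kappa,a+\kappa]\times[\kappa,a'-\kappa]$ excludes such an open crossing.

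**(F4)** Fix an interval on each vertical side of a rectangle. Consider the open crossings from the left interval to the right one that touch the vertical sides only at their ends. If there is one, there is a lowest one. The event that the lowest equals $\gamma$ is determined by the edges having a portion on or below $\gamma$. The same holds for the highest crossing. For mixed graphs this is the extremal-path observation of [1, Section 3.1].

Criticality enters only through the next lemma. Criteria of this kind are classical, and are used in the same way in [5].

**Lemma 4.** *There is an absolute constant $\eta\in(0,1)$ such that, for a critical model and any coordinates with $\kappa\le1/100$, the following hold.*

*(i) With probability at least $\eta$, the square $[-2,2]^2$ contains an open path with $\|b\|\ge1$.*

*(ii) Let $h_1$ be the infimum, over translates of $[0,5]\times[0,1]$, of the probability of a left-to-right crossing. Let $h_2$ be the corresponding infimum for bottom-to-top crossings of $[0,1]\times[0,5]$. Then $\min(h_1,h_2)\le1-\eta$.*

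*Proof.* Each event involves a bounded number of edges. So if (i) or (ii) fails, it also fails for all nearby parameter vectors.

Suppose (i) fails. Call a unit grid square active if an open path with $\|b\|=1$ starts in it. By stopping paths when their displacement first has norm 1, we see that activity is a finite-range dependent event of probability less than $\eta$. An infinite open path gives an infinite connected set of active squares. For small $\eta$, a Peierls argument excludes this at all nearby parameters. This contradicts criticality.

Suppose (ii) fails. Put $S_{ij}=[2i,2i+1]\times[2j,2j+1]$. Call $(i,j)$ good if

- the rectangle spanned by $S_{ij}$ and $S_{i+2,j}$ is crossed from left to right, and
- for $a=1,2$, the rectangle spanned by $S_{i+a,j}$ and $S_{i+a,j+2}$ is crossed from bottom to top.

Each such crossing contains, in order, crossings of its three squares. A horizontal and a vertical crossing of the same square meet. So an infinite sequence of good sites with steps $(1,2)$ and $(2,1)$ yields an infinite open path.

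Goodness is finite-range dependent and has probability at least $1-3\eta$. For small $\eta$, such a sequence exists with positive probability [11], at all nearby parameters. This again contradicts criticality. $\square$

Call a unit vector $u$ *$(w,c)$-passable* if, for every $\ell\ge1$, every $\ell w\times w$ rectangle with long sides parallel to $u$ is crossed lengthwise in direction $u$ with probability at least $c^\ell$. Passability survives changes of coordinates of bounded distortion, with new constants.

**Observation.** Let $u,u'$ be $(w,c)$-passable, with an angle in $[\theta,\pi-\theta]$ between them. Let $T$ map the coordinate vectors to $Mu$ and $Mu'$, where $M$ is large in terms of $w$ and $\theta$. Then (1), and its version with the coordinates exchanged, hold for $T$ with a constant depending only on $w,c,\theta,M$. To see this, cross a rectangle of width $w$ that runs along the midline of $TR$ and extends beyond both ends.

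**Lemma 5.** *If $u,u'$ are as in the Observation, then every direction between them is $(w',c')$-passable, where $w',c'$ depend only on $w,c,\theta$.*

*Proof.* Use the coordinates given by $T$. A line with direction in the first quadrant stays within bounded distance of an up-right staircase of squares $S_{ij}$. Ask that the rectangle spanned by each maximal straight run of the staircase be crossed lengthwise in the positive direction. Consecutive crossings meet in the corner squares, and each crossing traverses its first square before its last. So they join up into one open path. By (F1), the probability is at least exponential in the length of the staircase. $\square$

## 3. From short crossings to long ones

The model in this section need not be critical. The proposition says that short paths which are not all nearly parallel can be used to glue long paths together.

**Proposition 6.** *Let $d,C$ be positive integers and $c>0$. There are positive constants $\kappa_0,\theta,w,c'$, depending only on $D,d,C,c$, with the following property. Suppose that $\kappa\le\kappa_0$, that $\varphi$ is a functional of Euclidean norm 1, and that:*

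*(i) for every unit functional $\psi$, with probability at least $c$ the disc $B(d)$ contains an open path with $|\psi(b)|\ge1$;*

*(ii) with probability at least $c$ the disc $B(C)$ contains an open path with $\varphi(b)\ge50d$.*

*Then there are $(w,c')$-passable vectors $u,u'$ with $\varphi(u),\varphi(u')\ge\theta$ and an angle in $[\theta,\pi-\theta]$ between them.*

*Proof.* The positive constants $c_1,c_2,\dots$ below depend only on $D,d,C,c$. Rotate the picture so that $\varphi$ is the first coordinate. Put
$$m=22d,\quad H=2C,\quad h=2H,\quad \varepsilon=\frac1{12000\,d\,(2D+3)},\quad n=\frac{H}{10\varepsilon}.$$
By (ii) we have $C\ge25d$, so $h\ge100d$.

Apply (i) to $20d$ equally spaced directions in $[0,\pi)$. By (F1), all these events hold with probability at least $c^{20d}$. Take one of the paths, with displacement $b_1$. Take a second, with displacement $b_2$, for the $\psi$ closest to perpendicular to $b_1$. Then $|\det(b_1,b_2)|\ge1-\pi/20$.

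If the mesh is small, a change of coordinates arbitrarily close to the identity makes $\varepsilon\mathbf Z^2\subset\Lambda$. We make this change. Afterwards:

- With probability at least $c^{20d}$, the disc $B(2d)$ contains two open paths $\beta_1,\beta_2$, of diameter at most $3d$, whose displacements satisfy $|\det(b_1,b_2)|\ge1/3$. Call this event $\mathcal N$.
- With probability at least $c$, the disc $B(H)$ contains an open path whose first coordinate increases by at least $45d$.

In this proof, a crossing of a vertical strip goes from left to right and touches the sides only at its ends. It has *type* $(a,a')$, for integers $a,a'$, if it starts at a height in $[a\varepsilon,(a+1)\varepsilon]$ and ends at a height in $[a'\varepsilon,(a'+1)\varepsilon]$. Its *rise* is $a'-a$.

If one crossing of a strip starts lower and ends higher than another, the two meet. The start of either is then joined to the end of the other.

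Since $45d\ge2m+\varepsilon$, the long path crosses a translate of $[0,2m]\times\mathbf R$ by a multiple of $\varepsilon$. There are boundedly many translates and types. So there are integers $a_0,\dots,a_3$ such that the following increasing event $E$ has probability at least $c_1$:

> Some open path in $[-h,h]\times[-H,H]$ contains a crossing $\alpha$ of $[0,m]\times\mathbf R$ of type $(a_0,a_1)$, and later a crossing $\alpha'$ of $[m,2m]\times\mathbf R$ of type $(a_2,a_3)$.

Write $r_1=a_1-a_0$ and $r_2=a_3-a_2$.

**Claim.** *For some type with rise $r_1+10$ or $r_1-10$, the box $S=[0,m]\times[-h,h]$ has an open crossing of that type with probability at least $c_2$.*

We prove the Claim in Section 3.1, and call such a crossing a *ramp*. First we use it to join translates of $E$.

For an integer $s$, put $t=s+a_2-a_0$, and consider the translate of $E$ by $(m,t\varepsilon)$. Its crossing $\alpha$ lies in the same strip as the crossing $\alpha'$ of the original $E$. Its type is $(a_2+s,\ a_3+s+r_1-r_2)$. We want the start of $\alpha'$ to be joined to the end of this $\alpha$.

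*Case 1: $|r_1-r_2|\ge3$.* Take $s\in\{1,2\}$ if $r_2>r_1$, and $s\in\{-1,-2\}$ otherwise. The two crossings change order, so they meet.

*Case 2: $|r_1-r_2|\le2$.* Suppose that the ramp has rise $r_1+10$; the other sign is treated by reversing the inequalities. Place a ramp in this strip with starting index $a_2-1$. Its final index is at least $a_3+7$, so it meets $\alpha'$. We obtain a crossing from the start of $\alpha'$ to the end of the ramp. For $s\in\{1,2\}$, the crossing $\alpha$ starts above this one and has final index at most $a_3+4$. So these two meet as well.

In both cases we have two consecutive values of $t$, with $|t|\varepsilon\le3H$, for which the joining works. Fix one of them. Ask for $k$ successive translates of $E$ by $(m,t\varepsilon)$, together with the ramps if they are needed. In each copy $\alpha$ precedes $\alpha'$, so the pieces form one open path.

This path runs from near the origin to near $k(m,t\varepsilon)$, within bounded distance of the segment between them. By (F1) the probability is at least $(c_1c_2)^k$. Hence the direction of $(m,t\varepsilon)$ is passable. The two values of $t$ give $u$ and $u'$. Undoing the small change of coordinates completes the proof. $\square$

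### 3.1. *Proof of the Claim*

For $1\le j\le n$, a *$j$-rail* is an open crossing of $S$ of type $(a_0+10j,\ a_1+10j)$. Since $10n\varepsilon=H$, a $j$-rail exists with probability at least $c_1$. By (F1), rails exist for all $j$ with probability at least $c_1^n$.

Let $\mathcal T$ be the event that, for some $j<n$, the box $S$ has an open crossing of one of the types
$$(a_0+10j,\ a_1+10(j+1)),\qquad (a_0+10(j+1),\ a_1+10j).$$
These are boundedly many types, each of rise $r_1\pm10$. So it suffices to bound $P(\mathcal T)$ from below.

Let $\mathcal O$ be the event that all rails exist and $\mathcal T$ fails. Then
$$P(\mathcal T)+P(\mathcal O)\ge c_1^n.\tag{3}$$
Let $L_j$ and $U_j$ be the lowest and highest $j$-rails. On $\mathcal O$, no $j$-rail meets a $(j+1)$-rail. Thus $U_j$ lies strictly below $L_{j+1}$.

For disjoint crossings $\gamma$ below $\gamma'$, consider the edges that lie in the open strip $0<x<m$ and, apart from their endpoints, strictly between $\gamma$ and $\gamma'$. Let $q(\gamma,\gamma')$ be the probability that these edges contain an open path from one of the two curves to the other.

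By (F4), these edges are independent of the event $\{L_j=\gamma,\ U_{j+1}=\gamma'\}$. On that event, such a path makes $\mathcal T$ occur. Therefore
$$E\big[q(L_j,U_{j+1});\ \mathcal O\big]\le P(\mathcal T)\qquad(1\le j<n).\tag{4}$$
We shall show that, on $\mathcal O$,
$$\sum_{j<n}q(L_j,U_{j+1})\ge c_3:=\frac{c^{20d}}{150h^2}.\tag{5}$$
Together, (4) and (5) give $c_3P(\mathcal O)\le nP(\mathcal T)$. With (3), this proves the Claim.

To prove (5), fix the rails, which are now deterministic curves. For a point $z$ in the strip, let its *rank* $r(z)$ be the number of curves $L_j$ that lie strictly below $z$. Each edge in the interior of the strip belongs to at most one $L_j$. So the ranks of two interior points in one translate of $\Delta$ differ by at most $D$.

Let $\omega$ be an independent configuration. Let $W$ be the event that $\omega$ has an open path, using only edges in the open strip, whose endpoints have ranks differing by at least 3. Such a path contains a passage between $L_j$ and $U_{j+1}$ for some $j$. Hence the left side of (5) is at least $P(W)$.

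Let $Z=\Lambda\cap[-2h,2h]^2$. By translation invariance, $P(W)$ is the expected fraction of $v\in Z$ for which $\omega+v\in W$. We bound this fraction from below when $\omega\in\mathcal N$.

Let $\beta_1,\beta_2$ be the two short paths, with starting points $z_1,z_2$. The cells of the lattice $\Gamma=\mathbf Zb_1+\mathbf Zb_2$ have area at least $1/3$ and diameter at most $6d$. Consider the vertical segment
$$\sigma=\{m/2\}\times[-h-10d,\ h+10d].$$
Its $6d$-neighbourhood has area at most $48dh$.

Take any translate of $\Gamma$. At most $144dh$ of its cells meet $\sigma$, and they form a connected set. So this translate contains a walk with steps $\pm b_1,\pm b_2$ that

- stays within $6d$ of $\sigma$,
- starts below $S$ and ends above $S$, and
- has at most $600dh$ steps.

Along the walk, the rank goes from 0 to $n$. Some step therefore changes it by at least $n/(600dh)=2D+3$.

For $i=1,2$, let $A_i$ be the set of points $z$ such that $z$ and $z+b_i$ are within $6d$ of $\sigma$ and
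$$|r(z+b_i)-r(z)|\ge2D+3.$$
We have shown that $A_1\cup A_2$ meets every translate of $\Gamma$. Its area is thus at least $1/3$, and some $A_i$ has area at least $1/6$.

For $z\in A_i$, choose $v\in\Lambda$ with $z\in z_i+v+F$. Then $v\in Z$, and the edges of $\beta_i+v$ lie in the open strip. The ranks of the endpoints of $\beta_i+v$ are within $D$ of $r(z)$ and $r(z+b_i)$. So they differ by at least 3, and $\omega+v\in W$.

It follows that at least $1/(6\,\mathrm{area}(F))$ elements $v$ of $Z$ satisfy $\omega+v\in W$. Since $|Z|\,\mathrm{area}(F)\le25h^2$, they form a fraction at least $1/(150h^2)$ of $Z$. As $P(\mathcal N)\ge c^{20d}$, we obtain (5). $\square$

## 4. Proof of Theorem 1

In this section the constants depend only on $D$ and on the parameters shown, unless stated otherwise. Diameters are taken in the maximum norm.

### 4.1. *The choice of coordinates*

Let $\mathcal P$ be a $\Lambda$-invariant family of paths. Let $X(\mathcal P,A)$ be the largest number of open paths of $\mathcal P$ inside $A$, no two of which use the same edge. In the original coordinates, put
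$$\operatorname{dens}(\mathcal P)=\limsup_{R\to\infty}\frac{EX(\mathcal P,B(R))}{\pi R^2}.$$
This is subadditive in $\mathcal P$.

Take any coordinates with $\kappa\le1/100$, and let $V$ be the original area of their unit square. Then, for $r\ge1$ and integers $M\ge1$,
$$EX(\mathcal P,[-r,r]^2)\le(2r+1)^2\,V\operatorname{dens}(\mathcal P),\tag{6}$$
$$V\operatorname{dens}(\mathcal P)\le EX(\mathcal P,[-r-1,r+1]^2)\quad\text{if all paths in $\mathcal P$ have diameter at most }r,\tag{7}$$
$$\operatorname{dens}(\text{diameter}\ge2M)\le M^{-1}\operatorname{dens}(\|b\|\ge1).\tag{8}$$
For (6), pack the plane with separated lattice translates of the square. For (7), assign each path to the unit grid square in which it starts. For (8), note that a path of diameter at least $2M$ crosses $M$ parallel strips of width 1 at mutual distance at least 1.

For a linear functional $\varphi$ and $\rho>0$, define
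$$\nu(\varphi)=\operatorname{dens}(|\varphi(b)|\ge1),\qquad \Phi_\rho=\{\varphi:\nu(\varphi)\le\rho\}.$$
The function $t\mapsto\nu(t\varphi)$ is nondecreasing for $t>0$.

A path with a long displacement uses proportionally many edges. So $\nu(\varphi)\to0$ as $\varphi\to0$, and $\Phi_\rho$ is a neighbourhood of 0. Since the model is two-dimensional, a compactness argument shows that $\nu$ is bounded away from 0 on every circle about 0. Hence $\Phi_\rho$ shrinks to $\{0\}$ as $\rho\downarrow0$.

For small $\rho$, choose $\varphi_1,\varphi_2\in\Phi_\rho$ whose determinant has at least half the largest possible absolute value. By Cramer's rule,
$$a_1\varphi_1+a_2\varphi_2\in\Phi_\rho\quad\Longrightarrow\quad|a_1|,|a_2|\le2.\tag{9}$$
We call $(\varphi_1,\varphi_2)$ the *$\rho$-coordinates*, and write $\|\cdot\|_\rho$ for their maximum norm. Their mesh tends to 0 with $\rho$. From now on, $\rho$ is small enough for all the mesh conditions below.

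**Lemma 7.** *In $\rho$-coordinates, $\rho V\ge\eta/50$. There is an absolute $c>0$ such that, for every unit functional $\psi$, with probability at least $c$ the square $[-9,9]^2$ contains an open path with $|\psi(b)|\ge1/3$.*

*Proof.* We have $\operatorname{dens}(\|b\|\ge1)\le\nu(\varphi_1)+\nu(\varphi_2)\le2\rho$. Lemma 4(i) and (6) give $2\rho V\ge\eta/25$.

By (9), $3\psi\notin\Phi_\rho$. So the paths with $|\psi(b)|\ge1/3$ have density more than $\rho$. By (8), the paths of diameter at least 8 have density at most $\rho/2$. Thus the family of paths with $|\psi(b)|\ge1/3$ and diameter at most 8 has density at least $\rho/2$.

By (7), the expected value of $X$ for this family in $[-9,9]^2$ is at least $\rho V/2\ge\eta/100$. Now use (F2). $\square$

### 4.2. *Open paths and dual paths*

Magnify the $\rho$-coordinates by 3. Lemma 7 gives hypothesis (i) of Proposition 6 with $d=40$.

Now apply Lemma 4(i) at scale 2000. With probability at least $\eta$, the disc $B(6000)$ contains an open path with $\|b\|\ge2000=50d$. So hypothesis (ii) holds with probability at least $\eta/4$ for one of the four signed coordinate functionals.

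Returning to $\rho$-coordinates, we conclude:
$$\text{there are passable vectors }u,u'\text{ with an angle in }[\theta,\pi-\theta]\text{ between them.}\tag{10}$$
The constants here do not depend on $\rho$.

**Lemma 8.** *For each $s\ge1$ there is $r(s)$ with the following property. In $\rho$-coordinates, for every unit functional $\varphi$, with probability at least $\eta/2$ the disc $B(r(s))$ contains a dual path with $\varphi(b)\ge s$.*

*Proof.* Rotate so that $\varphi$ is the first coordinate, and put $a=2s$. One of $u,u'$ has a first coordinate of absolute value at least $\sin(\theta/2)$.

So there are constants $r_1(s)$ and $c_1(s)>0$ such that every translate of $[0,5a]\times[0,r_1]$ is crossed horizontally, in a fixed direction, with probability at least $c_1$. By independence, there is then $K=K(s)\ge1$ such that every translate of $[0,5a]\times[0,K]$ is crossed in that direction with probability at least $1-\eta/2$.

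Apply Lemma 4(ii) in the coordinates $(\pm x/a,\ y/K)$, with the sign given by this direction. It shows that some translate of $[0,a]\times[0,5K]$ fails to have a bottom-to-top crossing with probability at least $\eta/2$.

On that event, (F3) gives a dual path whose first coordinate increases by at least $a-6\kappa\ge s$. A lattice translation brings the rectangle near the origin. $\square$

By Lemma 8, the dual model satisfies both hypotheses of Proposition 6 for every unit $\varphi$, with $d=\lceil r(1)\rceil$ and $C=\lceil r(50d)\rceil$. So there is $\theta_1>0$ such that, for every unit $\varphi$, some dual-passable vector $v$ has $\varphi(v)\ge\theta_1$. The constants are uniform in $\varphi$.

Start from one such vector $v_0$. Given $v_k$, let $\varphi$ be the inner product with $v_k$ turned counterclockwise by a right angle, and let $v_{k+1}$ be the resulting vector. The counterclockwise angle from $v_k$ to $v_{k+1}$ lies in $[\theta_1,\pi-\theta_1]$.

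Lemma 5 fills in each of these arcs, and boundedly many of them cover the circle. Therefore
$$\text{every direction is passable for the dual model, with uniform constants.}\tag{11}$$

Let $T_\rho$ map the coordinate vectors to $Mu$ and $Mu'$, where $M$ is a large constant. By (10) and the Observation, (1) holds for $T_\rho$.

For (2), take a rectangle of constant width that runs along the midline of $T_\rho R$ and extends beyond both ends. By (11) and (F1), it has dual lengthwise crossings in both directions with probability at least $c^\ell$. By (F3), these exclude open crossings of $T_\rho R$ the short way, in either direction. The argument with the coordinates exchanged is the same.

Four applications of (2), with (F1), give
$$P\big(\text{no open path goes from }z+T_\rho Q\text{ to the boundary of }z+2T_\rho Q\big)\ge c\tag{12}$$
for all $z$, after decreasing $c$.

### 4.3. *Passing to the next scale*

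It remains to choose a sequence of values of $\rho$. Fix $K\ge1$ and work in $\rho$-coordinates, with Euclidean norm $|\cdot|$. We claim that there are $\rho'\le\rho$ and a constant $K'=K'(K)$ such that
$$|z|/K'\le\|z\|_{\rho'}\le|z|/K\qquad\text{for all }z.\tag{13}$$

By (10) and (6), there is $a=a(K)>0$ such that $V\nu(\psi/K)\ge2a$ for all unit $\psi$. We may assume that $a\le\eta/50$. Put $\rho'=a/V$, so that $\rho'\le\rho$ by Lemma 7. Every functional in $\Phi_{\rho'}$ then has norm less than $1/K$. This is the upper bound in (13).

For the lower bound, use for a moment the coordinates in which $T_\rho Q$ becomes $Q$. They have bounded distortion relative to the $\rho$-coordinates. Let $\mathcal P$ be the family of paths with $\|b\|=3$ and diameter at most 6.

By (12) and (F1), we have $X(\mathcal P,[-7,7]^2)=0$ with probability at least $c^{49}$. By (F2) and (7), $V\operatorname{dens}(\mathcal P)$ is bounded. Every path with $\|b\|\ge3$ has an initial piece in $\mathcal P$.

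So (8), applied at scale 3, gives a constant $K''=K''(K)$ such that $V\nu(\psi/K'')\le a$ for all unit $\psi$. That is, $\psi/K''\in\Phi_{\rho'}$. Applying (9) for $\rho'$ gives $|\psi(z)|\le4K''\|z\|_{\rho'}$. This proves (13).

The parallelogram $T_\rho Q$ is comparable, up to constant factors, with the unit ball of $\|\cdot\|_\rho$, and likewise for $\rho'$. For a large constant $K$, (13) therefore gives
$$2T_\rho Q\subset T_{\rho'}Q\subset c^{-1}T_\rho Q,$$
after decreasing $c$ once more. Starting from a small $\rho$ and iterating proves Theorem 1. $\square$

*Proof of Corollary 3.* (a) The annuli $2T_kQ\setminus T_kQ$ with $k$ odd are independent. The number of them inside $B(r)$ grows at least like a constant times $\log r$. By (12), each blocks all outgoing open paths with probability at least $c$. For the contact process the same argument applies once Theorem 2 is proved.

(b) The set $\Phi_\rho$ is invariant under the rotation. It therefore contains two functionals of nearly maximal Euclidean norm whose determinant is comparable with the square of that norm. By the choice of $\varphi_1,\varphi_2$, the $\rho$-coordinates differ from a dilation of the original ones by a map of bounded distortion.

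The rotations of a passable direction are passable, so Lemma 5 makes every direction passable. By (11), the same holds for the dual. By (13), the unit lengths along our sequence of values of $\rho$ have bounded ratios. Given $r$, use a member of the sequence whose unit length is a small constant multiple of $r$. $\square$

## 5. Proof of Theorem 2

Let $q$ be the period of the rates. In the space-time diagram, each line $\{x\}\times\mathbf R$ carries recovery marks at rate $\delta_x$, and arrows go from $y$ to $x$ at rate $\lambda(x,y)$; see [10]. An open path moves upward along these lines without passing a recovery mark, and may follow arrows. The process survives iff there is an unbounded open path with positive probability.

Dual paths move along the lines $\{x+\frac12\}\times\mathbf R$. They go upward without crossing a leftward arrow, and downward without crossing a rightward arrow. They may jump one unit to the left anywhere, and one unit to the right through a recovery mark.

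Take $\Lambda=q\mathbf Z\times\mathbf Z$ and $\Delta=[-q-1,q+1]\times[-1,1]$. Read "no two paths use the same edge" as "the paths are disjoint". Apart from Proposition 6, Sections 2 and 4 used only the following properties, all of which hold here.

- Facts (F1)–(F3). They are standard for the diagram; see [3] for the BK inequality.
- Continuity in the parameters of probabilities of events in bounded regions, uniformly in their position. This follows by coupling the Poisson processes.
- The convergence $\nu(\varphi)\to0$ as $\varphi\to0$. A path with a long displacement contains proportionally many arrows or a proportionally long time interval.
- Two-dimensionality. With positive probability a path stays at one site for any given time, and with positive probability it travels any given distance within unit time.

So it suffices to establish Proposition 6 for the open paths and for the dual paths of the diagram. We discretize time, as in [1, Section 4].

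Let $G_M$ have vertex set $\mathbf Z\times M^{-1}\mathbf Z$. A vertical edge is open upward iff its time interval contains no recovery mark, and is never open downward. The horizontal edge at time $k/M$ is open from $y$ to $x$ iff there is an arrow from $y$ to $x$ during $[k/M,(k+1)/M)$.

This is a periodic planar model with lattice $q\mathbf Z\times M^{-1}\mathbf Z$. We may use the set $[-q-1,q+1]\times[-1/M,1/M]$ in the role of $\Delta$. Its mesh is then at most that of the diagram, and its constant $D$ is bounded in terms of $q$, uniformly in $M$.

In a bounded region, almost surely for all large $M$, the times of the marks and arrows differ by more than $3/M$. The open paths of $G_M$ and those of the diagram then approximate one another within $2/M$ in time. The same is true of the dual paths.

If the diagram satisfies the hypotheses of Proposition 6, then $G_M$ satisfies them for large $M$, with $c/2$ in place of $c$ and with errors in the lengths that tend to 0. The proof of the proposition allows such errors, since it uses only the event $\mathcal N$ and a gain of $45d$. Thus $G_M$ has two passable directions, with constants independent of $M$.

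Pass to a subsequence along which these directions converge. The limiting directions are passable for the diagram, with width $2w$ and a smaller positive constant. This proves Proposition 6 for the diagram, and the same argument applies to its dual paths. The proof in Section 4 now gives Theorem 2. $\square$
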